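\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\dy}{\,{\rm d}y}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Non-uniqueness for the $p$-Laplace system]{On non-uniqueness for the $p$-Laplace system with H\"older continuous boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the classical Dirichlet problem for the $p$-Laplace system is ill-posed for every $p\in(1,\infty)\setminus\{2\}$ and all dimensions $n,N\ge2$. On any bounded $C^2$ domain, an arbitrarily small H\"older continuous perturbation of any Lipschitz boundary datum admits a continuum of solutions. These solutions are H\"older continuous up to the boundary, are $C^1$ inside, and minimize the strictly convex $p$-energy on every compact subdomain. We also show that uniqueness holds for data in $C^{0,\alpha}$ when $\alpha$ exceeds an explicit number smaller than the energy exponent $1-1/p$. Hence, unlike the scalar equation, the system has a positive critical H\"older exponent for uniqueness. Non-uniqueness for the parabolic system follows.
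\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Dirichlet problem for the $p$-Laplace system. The data are a bounded domain $\Omega\subset\R^n$ with $n\ge2$, an exponent $p\in(1,\infty)$ and a continuous map $g:\partial\Omega\to\R^N$. One looks for a continuous map $u:\overline\Omega\to\R^N$ such that
\begin{equation}\label{eq:sys}
\left\{\ \begin{aligned}
-\Div\big(|\nabla u|^{p-2}\nabla u\big)&=0&&\text{in }\Omega,\\
u&=g&&\text{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
This is the Euler--Lagrange system of the strictly convex energy $\int|\nabla u|^p\dx$. We ask whether $g$ determines $u$.

For $N=1$ it does, by the comparison principle, on which Perron's method and nonlinear potential theory are built \cite{HKM}. For $p=2$ the system decouples. In the remaining cases comparison is not available, but much of the scalar theory has been recovered by other means. Solutions have locally H\"older continuous gradients \cite{Uhl77,Tol83,AF89}, and they stay in the convex hull of their boundary values, see e.g.\ \cite{DKS13}. For regular boundary data, Chen and DiBenedetto \cite{CD89} proved H\"older continuity up to the boundary with every exponent below one, and Foss \cite{Fos08} and B\"ogelein \cite{Bog15} obtained global Lipschitz bounds. Global Calder\'on--Zygmund estimates are due to B\"ogelein \cite{Bog14}. Bul\'{\i}\v{c}ek, Byun, Kaplick\'y, Oh and Schwarzacher \cite{BBKOS} extended them to Reifenberg flat domains and to all boundary values with an extension in $W^{1,r}$, $r\ge p$, or in its parabolic counterpart.

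In these global results the boundary values have an extension of finite energy, and the solution is unique by monotonicity. A datum in $C^{0,\alpha}(\partial\Omega)$ is guaranteed to have such an extension only if $\alpha>1-1/p$. To our knowledge, it has not been decided whether \eqref{eq:sys} is well-posed for all continuous data, or for all H\"older continuous data.

We show that it is not, for any $p\ne2$. The known examples of non-uniqueness for related problems have other causes. The area functional of Lawson and Osserman \cite{LO77} is not convex. The examples of Sheffield and Smart \cite{SS12} concern Lipschitz extensions, which correspond to $p=\infty$. The very weak solutions of Colombo and Tione \cite{CT} have infinite energy in the interior. Our solutions enjoy the full interior regularity of \cite{Uhl77} and attain their boundary values at every point.

The starting point is a discovery of Wolff \cite{Wol07} for $p>2$ and Lewis \cite{Lew88} for $p<2$. A bounded solution in a half-plane with periodic boundary values $F$ converges to a constant $\Gamma(F)$ far from the boundary, and this constant need not be the mean of $F$. Wolff used gap series built on this fact to disprove Fatou's theorem for the scalar equation. For $N=1$ the map $\Gamma$ is still $1$-Lipschitz in the supremum norm. Our first observation is that for $N\ge2$ the non-linearity of $\Gamma$, together with its invariance under rotations of the target, destroys this property. As a consequence, rapid oscillations can be added to two boundary data in such a way that the data move closer together while the two solutions hardly change.

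Repeating this operation leads to a continuous datum with two solutions. To obtain a H\"older continuous one, we need polynomial control of all parameters. It is provided by two results. Theorem~\ref{thm:layer} gives an algebraic rate for boundary layers of the $p$-Laplace system, with no non-degeneracy assumption. Theorem~\ref{thm:gain} shows that $\Gamma$ is not uniformly H\"older continuous with any exponent, and that this is witnessed by profiles of polynomial complexity. Boundary layer limits such as $\Gamma$ are familiar from homogenization \cite{GM12}, and our decay estimates use compactness in the spirit of Avellaneda and Lin \cite{AL87}.

\subsection{Assumptions on the boundary}
Throughout, $\Omega$ is a bounded domain of class $C^2$ with inner unit normal $\nu$. We write $d(x)$ for the distance from $x$ to $\partial\Omega$, and $\bar x$ for a nearest boundary point. For a function $g$ on any set, $[g]_\alpha$ is its H\"older seminorm and $\|g\|_\alpha:=\|g\|_\infty+[g]_\alpha$.

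\begin{definition}
A map $u\in W^{1,p}_{\rm loc}(U;\R^N)$ is {\bf $p$-harmonic} in an open set $U$ if $\int_U|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\dx=0$ for all $\varphi\in C_0^\infty(U;\R^N)$. A {\bf solution} of \eqref{eq:sys} is a map $u\in C(\overline\Omega;\R^N)$ that is $p$-harmonic in $\Omega$ and equals $g$ on $\partial\Omega$.
\end{definition}

If $g$ is Lipschitz, $u_g$ denotes the minimizer of the $p$-energy in $W^{1,p}(\Omega;\R^N)$ with trace $g$. We will see in Lemma~\ref{lem:global} that $u_g$ is a solution. The same lemma shows that every datum in $C^{0,\alpha}$, $0<\alpha<1$, has a solution, and that all its solutions lie in $C^{0,\alpha}(\overline\Omega)$.

\subsection{Assumptions on the non-linearity}
We work with the model non-linearity $A(X):=|X|^{p-2}X$, $X\in\R^{n\times N}$, and put $D(X,Y):=(A(X)-A(Y))\cdot(X-Y)$. We use the standard equivalences
\begin{equation}\label{eq:alg}
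|A(X)-A(Y)|\simeq(|X|+|Y|)^{p-2}|X-Y|,\qquad D(X,Y)\simeq(|X|+|Y|)^{p-2}|X-Y|^2,
\end{equation}
and their consequence $|X|^p\le c\,(D(X,Y)+|Y|^p)$. The main result is the following.

\begin{theorem}\label{thm:main}
Let $n,N\ge2$ and $p\in(1,\infty)\setminus\{2\}$. There exists $\alpha=\alpha(n,N,p)\in(0,1)$ such that the following holds for every bounded $C^2$ domain $\Omega\subset\R^n$, all Lipschitz maps $g,h:\partial\Omega\to\R^N$ and every $\eps>0$.
\begin{enumerate}
\item[(i)] There is $f\in C^{0,\alpha}(\partial\Omega;\R^N)$ with $\|f-g\|_\alpha\le\eps$ such that \eqref{eq:sys} with datum $f$ has a continuum of different solutions.
\item[(ii)] There is $f\in C^{0,\alpha}(\partial\Omega;\R^N)$ such that \eqref{eq:sys} with datum $f$ has solutions $u$ and $v$ with
\[
\|u-u_g\|_{L^1(\Omega)}+\|v-u_h\|_{L^1(\Omega)}\le\eps .
\]
\end{enumerate}
\end{theorem}

Thus the data with infinitely many solutions are dense in $C(\partial\Omega;\R^N)$, and any two solutions with Lipschitz data can be approximated by two solutions that share their boundary values. In the opposite direction, uniqueness persists below the energy exponent.

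\begin{theorem}\label{thm:unique}
Let $p\in(1,\infty)\setminus\{2\}$ and set
\[
q_*:=\frac{2p}{p-2\sqrt{p-1}},\qquad \alpha_*:=\frac{p-1}{p-2+q_*}.
\]
If $g\in C^{0,\alpha}(\partial\Omega;\R^N)$ with $\alpha\in(\alpha_*,1)$, then \eqref{eq:sys} has exactly one solution.
\end{theorem}

\begin{remark}
Since $q_*>2$, we have $\alpha_*<1-1/p$. Moreover, $\alpha_*\sim(p-2)^2/16$ as $p\to2$. By the two theorems, the infimum of the exponents $\alpha$ for which all $C^{0,\alpha}$ data have a unique solution lies in $(0,\alpha_*]$ when $N\ge2$. We do not determine its value, and the exponent in Theorem~\ref{thm:main} is not explicit.
\end{remark}

\begin{remark}
The solutions in Theorem~\ref{thm:main} satisfy $|\nabla u|\le c\,d^{\alpha-1}$. So they lie in $W^{1,r}(\Omega)$ for $1\le r<1/(1-\alpha)$, and their differences lie in $W_0^{1,r}(\Omega)$. Hence the well-posedness for boundary values in $W^{1,r}$, $r\ge p$, that underlies \cite{BBKOS} fails for $r$ close to $1$, even among solutions that are regular in the interior.
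\end{remark}

Non-uniqueness carries over to the parabolic system
\begin{equation}\label{eq:par}
\left\{\ \begin{aligned}
\partial_tz-\Div A(\nabla z)&=0&&\text{in }(0,\infty)\times\Omega,\\
z&=u_0&&\text{on }(0,\infty)\times\partial\Omega,\\
z(0,\cdot)&=u_0&&\text{in }\Omega.
\end{aligned}\right.
\end{equation}
By a weak solution of \eqref{eq:par} we mean a bounded map $z$ such that $\nabla z\in L^p((0,T)\times K)$ and $z-u_0\in L^1(0,T;W^{1,1}_0(\Omega))$ for all $T>0$ and all compact $K\subset\Omega$, and such that
\[
\int_0^\infty\!\!\int_\Omega\big(A(\nabla z)\cdot\nabla\varphi-z\cdot\partial_t\varphi\big)\dx\dt=\int_\Omega u_0\cdot\varphi(0,\cdot)\dx
\]
for all $\varphi\in C_0^\infty([0,\infty)\times\Omega;\R^N)$.

\begin{corollary}\label{cor:par}
Let $n,N\ge2$, $p>\frac{2n}{n+2}$ and $p\neq2$. There is $u_0\in C^{0,\alpha}(\overline\Omega;\R^N)$ for which \eqref{eq:par} has two different weak solutions.
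\end{corollary}

Section~\ref{S2} contains boundary estimates that need no global energy bound, and the proof of Theorem~\ref{thm:unique}. Section~\ref{S3} treats periodic data on a half-space. In Section~\ref{S4} we transfer these results to $\Omega$ and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:par}.

\section{Elliptic systems: Estimates up to the boundary}\label{S2}

Constants $c$ depend on $n$, $N$, $p$, on the H\"older exponent under consideration, and on $\Omega$ when it is present. We use the interior regularity theorem of \cite{Uhl77,Tol83,AF89}, combined with the Caccioppoli inequality. It states that for some $\gamma_0=\gamma_0(n,N,p)>0$, every $p$-harmonic map in a ball $B_r$ satisfies
\begin{equation}\label{eq:int}
\sup_{B_{r/2}}\big(|u|+r|\nabla u|\big)+r^{1+\gamma_0}[\nabla u]_{\gamma_0;B_{r/2}}\le c\Big(\fint_{B_r}|u|^p\dx\Big)^{1/p}.
\end{equation}
In particular, a sequence of $p$-harmonic maps that is bounded in $L^p_{\rm loc}$ has a subsequence converging in $C^1_{\rm loc}$ to a $p$-harmonic map.

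Solutions of \eqref{eq:sys}, and the maps $u_g$, take values in the convex hull of $g(\partial\Omega)$. To see this, test with $(e\cdot u-M)_+e$, where $e\in\R^N$ and $M>\max e\cdot g$.

Write $x=(x',x_n)$. For a $C^1$ function $\phi$ with $\phi(0)=0$ we set
\[
Q_r^\phi:=\{|x'|<r,\ \phi(x')<x_n<\phi(x')+r\},\qquad S_r^\phi:=\{|x'|<r,\ x_n=\phi(x')\},
\]
and we omit the superscript if $\phi=0$.

\begin{lemma}\label{lem:comp}
For $\alpha\in(0,1)$ and $K\ge1$ there exist $\tau,\eps_0\in(0,\frac14)$, depending on $n,N,p,\alpha,K$, with the following property. Let $|\nabla\phi|\le\eps_0$, let $u$ be $p$-harmonic in $Q_1^\phi$, and suppose that some map $z$ satisfies
\[
\|z\|_{W^{1,p}(Q_1^\phi)}\le K,\qquad\|u-z\|_{L^p(Q_1^\phi)}+\|z\|_{L^1(S_1^\phi)}\le\eps_0 .
\]
Then $\big(\fint_{Q^\phi_\tau}|u|^p\dx\big)^{1/p}\le\frac14\tau^\alpha$.
\end{lemma}

\begin{proof}
Let $\phi_j,u_j,z_j$ satisfy the assumptions with $\eps_0=1/j$. Along a subsequence, $z_j(x',x_n+\phi_j(x'))$ converges weakly in $W^{1,p}(Q_1)$ and strongly in $L^p(Q_1)$ to a map $u$ with zero trace on $S_1$ and with $\|u\|_{L^p}\le K$. The maps $u_j(x',x_n+\phi_j(x'))$ have the same limit in $L^p(Q_1)$. By \eqref{eq:int}, $u$ is $p$-harmonic in $Q_1$. Its odd reflection across $S_1$ is $p$-harmonic as well, so \eqref{eq:int} gives $|u|\le c_1Kx_n$ in $Q_{1/4}$, with $c_1=c_1(n,N,p)$. If $\tau$ is fixed with $c_1K\tau\le\frac18\tau^\alpha$, the conclusion therefore holds for large $j$ in the subsequence. The lemma follows by contradiction.
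\end{proof}

\begin{lemma}\label{lem:local}
Let $\alpha\in(0,1)$. There is $\eps_1=\eps_1(n,N,p,\alpha)>0$ with the following property. Let $|\nabla\phi|\le\eps_1$, and let $u$ be $p$-harmonic in $Q_R^\phi$ and either continuous up to $S_R^\phi$ or in $W^{1,p}(Q_R^\phi)$. Assume that, for some $b\in\R^N$, $\eta\ge0$ and $\Lambda>0$,
\[
|u-b|\le\eta+\Lambda|x'|^\alpha\ \text{ on }S_R^\phi,\qquad|u-b|\le\eta+\Lambda R^\alpha\ \text{ in }Q_R^\phi .
\]
Then $|u(te_n)-b|+t|\nabla u(te_n)|\le c\,(\eta+\Lambda t^\alpha)$ for $0<t\le R/2$.
\end{lemma}

\begin{proof}
We may take $b=0$. Put $e(r):=\eta+\Lambda r^\alpha$ and $m(r):=(\fint_{Q_r^\phi}|u|^p\dx)^{1/p}$. We claim that there are $\vartheta,\eps_2\in(0,1)$ such that, for $r\le R$,
\begin{equation}\label{eq:step}
m(r)\le e(r)/\eps_2\quad\Longrightarrow\quad m(\vartheta r)\le\vartheta^\alpha e(r)/\eps_2 .
\end{equation}
By scaling we may assume $r=2$ and $e(2)=\eps_2$. Then $m(2)\le1$, and $|u|\le\eps_2$ on $S_2^\phi$.

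Let $\psi:=(1-2\eps_2/|u|)_+$. Let $\zeta$ be a Lipschitz cut-off that equals $1$ on $Q_1^\phi$ and vanishes near the side and the top of $Q_2^\phi$. Under either assumption on $u$, the map $\psi u\zeta^p$ is an admissible test function. Since $A(\nabla u)\cdot\nabla(\psi u)\ge\psi|\nabla u|^p$, Young's inequality gives
\[
\int\psi|\nabla u|^p\zeta^p\dx\le c\int_{Q_2^\phi}|u|^p|\nabla\zeta|^p\dx\le c .
\]
The map $z:=(1-4\eps_2/|u|)_+u$ vanishes on $S_1^\phi$, and it satisfies $|u-z|\le4\eps_2$ and $|\nabla z|^p\le2\psi|\nabla u|^p$. So $\|z\|_{W^{1,p}(Q_1^\phi)}\le K$ with $K$ independent of $\eps_2$. For small $\eps_1$ and $\eps_2$, Lemma~\ref{lem:comp} yields \eqref{eq:step} with $\vartheta=\tau/2$.

As $m(R)\le e(R)$ and $\vartheta^\alpha e(r)\le e(\vartheta r)$, induction gives $m(r)\le c\,e(r)$ for all $r\le R$. It remains to apply \eqref{eq:int} in $B_{t/4}(te_n)\subset Q^\phi_{2t}$.
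\end{proof}

\begin{lemma}\label{lem:global}
Let $\alpha\in(0,1)$. Let $u$ be a solution of \eqref{eq:sys} with datum $\tilde g$, or let $u=u_{\tilde g}$. If $\|\tilde g-g\|_\infty\le\eta$ and $\|g\|_\alpha\le\Lambda$, then
\begin{equation}\label{eq:global}
|u(x)-g(\bar x)|+d(x)|\nabla u(x)|\le c\,\big(\eta+\Lambda d(x)^\alpha\big)\qquad\text{in }\Omega,
\end{equation}
and $\|u\|_\alpha\le c\|\tilde g\|_\alpha$. The same statements hold, with $[\,\cdot\,]_\alpha$ in place of $\|\cdot\|_\alpha$, for bounded $p$-harmonic maps in a half-space that are continuous or locally $W^{1,p}$ up to the boundary.
\end{lemma}

\begin{proof}
Fix $R=R(\Omega)$ such that, in coordinates centred at any boundary point with $e_n=\nu$, we have $Q_R^\phi\subset\Omega$ and $S_R^\phi\subset\partial\Omega$ for some $\phi$ with $|\nabla\phi|\le\eps_1$. By the convex hull property, $|u-g(\bar x)|\le\eta+2\Lambda$ in $\Omega$. So \eqref{eq:global} follows from Lemma~\ref{lem:local} if $d(x)\le R/2$, and from \eqref{eq:int} otherwise. In a half-space we apply Lemma~\ref{lem:local} with $R$ large.

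Now take $g=\tilde g$ and $\eta=0$. To estimate $|u(x)-u(y)|$, use the gradient bound in \eqref{eq:global} if $|x-y|\le d(x)/2$. Otherwise pass through $g(\bar x)$ and $g(\bar y)$.
\end{proof}

We will use the following consequence of Lemma~\ref{lem:global} and \eqref{eq:int}:
\begin{equation}\label{eq:closed}
\parbox{0.82\textwidth}{If Lipschitz maps $g_j$ are bounded in $C^{0,\alpha}$ and converge uniformly to $f$, then a subsequence of $u_{g_j}$ converges uniformly, and in $C^1_{\rm loc}$, to a solution with datum $f$.}
\end{equation}
In particular, every $f\in C^{0,\alpha}$ has a solution.

For the rest of the paper we fix
\[
\beta:=1-\frac1{2p},\qquad\text{so that}\qquad\beta>\frac12\quad\text{and}\quad\beta p-p+1=\frac12 .
\]
The next lemma gives stability near a regular datum.

\begin{lemma}\label{lem:stab}
There is $\rho_0=\rho_0(\Omega)\in(0,1)$ with the following property. Let $g$ be Lipschitz with $\|g\|_\beta\le\Lambda$, and let $v\in C(\overline\Omega;\R^N)$ be $p$-harmonic in $\Omega$ with $|v|\le\Lambda$. Let $0\le2\rho_1\le\rho\le\rho_0$, $\rho>0$, and assume that $|v(x)-g(\bar x)|\le\Lambda\rho^\beta$ whenever $d(x)=\rho_1$. Then
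\[
\|v-u_g\|_{L^1(\Omega)}\le c\,\Lambda\rho^{1/(2p+2)} .
\]
In particular, $t\mapsto u_{(1-t)g+th}$ is continuous in $L^1(\Omega)$ for Lipschitz $g$ and $h$.
\end{lemma}

\begin{proof}
By homogeneity let $\Lambda=1$, and put $w:=v-u_g$. If $\rho_0$ is small, the domains $\{d>\rho_1\}$ are uniformly of class $C^2$, and $x\mapsto\bar x$ is Lipschitz on $\{d\le2\rho_0\}$. We apply Lemma~\ref{lem:global} to $v$ in $\{d>\rho_1\}$, with comparison datum $x\mapsto g(\bar x)$, and to $u_g$ in $\Omega$. This gives
\[
|w|+\rho\,(|\nabla v|+|\nabla u_g|)\le c\rho^\beta\qquad\text{on }\{\rho\le d\le2\rho\}.
\]
Let $\zeta:=\min\{1,(d/\rho-1)_+\}$ and $D:=D(\nabla v,\nabla u_g)$. Testing the difference of the two systems with $w\zeta$, we get
\[
\int_\Omega D\zeta\dx\le c\rho^{(\beta-1)(p-1)+\beta}=c\rho^{1/2}.
\]
If $p\ge2$, then $|\nabla w|^p\le cD$, and so $\int|\nabla w|\zeta\dx\le c\rho^{1/(2p)}$. If $p<2$, then \eqref{eq:alg} and \eqref{eq:int} give $|\nabla w|\le cD^{1/2}d^{(p-2)/2}$. Since $d^{p-2}$ is integrable, $\int|\nabla w|\zeta\dx\le c\rho^{1/4}$. In both cases $\int|w||\nabla\zeta|\dx\le c\rho^\beta$ and $\int|w|(1-\zeta)\dx\le c\rho$. The Poincar\'e inequality for $w\zeta$ gives the estimate. The last assertion is the case $\rho_1=0$.
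\end{proof}

We close the section with the uniqueness theorem. The angle condition in its proof is of the type known from the theory of $L^q$-dissipative operators \cite{CM05}.

\begin{proof}[The proof of Theorem~\ref{thm:unique}]
Existence follows from \eqref{eq:closed}. Let $u,v$ be two solutions, and put $w:=u-v$ and $\sigma:=A(\nabla u)-A(\nabla v)$. By Lemma~\ref{lem:global}, $|w|\le cd^\alpha$ and $|\sigma|\le cd^{(\alpha-1)(p-1)}$. Since $\alpha>\alpha_*$, we can choose $q\in(2,q_*)$ with
\[
\omega:=(\alpha-1)(p-1)+\alpha(q-1)>0 .
\]
If a symmetric matrix $S$ has spectrum in $[m_1,m_2]\subset(0,\infty)$, then $|\frac2{m_1+m_2}SX-X|\le\frac{m_2-m_1}{m_2+m_1}|X|$. So the angle between $X$ and $SX$ is at most $\arcsin\frac{m_2-m_1}{m_2+m_1}$.

Consider a point where $w\ne0$ and $\nabla w\ne0$. There $\sigma=S\nabla w$ with $S=\int_0^1A'(\nabla v+t\nabla w)\dt$, and we may take $m_2/m_1=\max\{p-1,\frac1{p-1}\}$. Also $\nabla(|w|^{q-2}w)=|w|^{q-2}S'\nabla w$, where $S'$ is symmetric with eigenvalues $1$ and $q-1$. Hence the angle between $\sigma$ and $\nabla(|w|^{q-2}w)$ is at most
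\[
\arcsin\frac{|p-2|}p+\arcsin\frac{q-2}q .
\]
This is less than $\pi/2$, because $q<q_*$ means $(1-\frac2p)^2+(1-\frac2q)^2<1$. Therefore $\sigma\cdot\nabla(|w|^{q-2}w)\ge c^{-1}|w|^{q-2}|\sigma||\nabla w|$ in $\Omega$, with $c$ depending also on $q$.

Testing with $|w|^{q-2}w\zeta$, where $\zeta$ is the cut-off from the previous proof, we obtain
\[
\int_\Omega|w|^{q-2}|\sigma||\nabla w|\,\zeta\dx\le c\rho^{\omega}.
\]
Let $\rho\to0$. Then $\nabla w=0$ wherever $w\ne0$. So $|w|^2$ is constant, and $w=0$.
\end{proof}

\section{Systems in the half-space: Periodic boundary data}\label{S3}

We identify $\R^2$ with $\C$. Let $\Pc$ be the space of $1$-periodic Lipschitz functions $F:\R\to\C$. For $F\in\Pc$, let $V_F(y,t)$ be the unique minimizer of $\int_0^\infty\int_0^1|\nabla V|^p\dy\dt$ among the maps that are $1$-periodic in $y$ and have trace $F$ on $\{t=0\}$. It is $p$-harmonic in the upper half-plane. It takes values in the convex hull of $F(\R)$, because the nearest point projection onto this set does not increase the energy. By Lemma~\ref{lem:global}, it is continuous up to the boundary.

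\begin{lemma}\label{lem:Gamma}
There is a point $\Gamma(F)$ in the convex hull of $F(\R)$ such that
\begin{equation}\label{eq:decay}
|V_F(y,t)-\Gamma(F)|+t|\nabla V_F(y,t)|\le c\|F\|_\infty/t .
\end{equation}
For $a,b\in\C$, $y_0\in\R$ and $t>0$ we have
\begin{equation}\label{eq:inv}
\Gamma\big(aF(\cdot+y_0)+b\big)=a\Gamma(F)+b,\qquad\Gamma\big(V_F(\cdot,t)\big)=\Gamma(F).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:int}, $|\nabla V_F|\le c\|F\|_\infty/t$. So the convex hull $K_t$ of $V_F(\R,t)$ has diameter at most $c\|F\|_\infty/t$. The map $V_F(\cdot,t+\cdot)$ is the minimizer for the datum $V_F(\cdot,t)$. Hence the sets $K_t$ decrease to a single point $\Gamma(F)$. Applying \eqref{eq:int} to $V_F-\Gamma(F)$ completes the proof of \eqref{eq:decay}. The identities \eqref{eq:inv} follow from the uniqueness of minimizers.
\end{proof}

We put $\Pc_0:=\{P\in\Pc:\Gamma(P)=0\}$. The assumption $p\ne2$ enters the construction through the following scalar result. It is due to Wolff \cite{Wol07} for $p>2$ and to Lewis \cite{Lew88} for $p<2$; see also the introduction of \cite{ALV22}.

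\begin{theorem}[Wolff, Lewis]\label{thm:WL}
Let $p\in(1,\infty)\setminus\{2\}$. There is a bounded Lipschitz function $\Phi:\R\times[0,\infty)\to\R$ that is $p$-harmonic in the open half-plane, is $1$-periodic in $y$, and satisfies $\lim_{t\to\infty}\Phi(y,t)=0$ and $\int_0^1\Phi(y,0)\dy\ne0$.
\end{theorem}

Put $f_0:=\Phi(\cdot,0)$. Then $\Phi=V_{f_0}$. Indeed, both maps are bounded and have gradients of order $1/t$. Testing over one period with their difference, cut off at height $T$, gives $\int_0^T\int_0^1D(\nabla\Phi,\nabla V_{f_0})\dy\dt\le CT^{1-p}\to0$. Thus $\Gamma(f_0)=0\ne\int_0^1f_0\dy$.

\begin{lemma}\label{lem:first}
Let $p\ne2$. There exist $H_1,H_2\in\Pc_0$ and $\theta\in(0,1)$ such that $|1+H_1-H_2|\le\theta$.
\end{lemma}

\begin{proof}
Suppose that $\re\Gamma(F)=\Gamma(\re F)$ for all $F\in\Pc$. Let $f_1,f_2\in\Pc$ be real and put $F:=f_1+if_2$. Applying this identity to $F$, $-iF$ and $(1-i)F$, and using \eqref{eq:inv}, we get
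\[
\Gamma(f_1+f_2)=\re\big((1-i)\Gamma(F)\big)=\re\Gamma(F)+\im\Gamma(F)=\Gamma(f_1)+\Gamma(f_2).
\]
Together with \eqref{eq:inv}, this gives $\Gamma(f_0)=\Gamma\big(\frac1m\sum_{j=1}^mf_0(\cdot+j/m)\big)$ for every $m$. These averages converge uniformly to $\int_0^1f_0\dy$. By the convex hull property, $\Gamma(f_0)=\int_0^1f_0\dy$, which is false.

So there is $F\in\Pc$ with $c_0:=\re\Gamma(F)-\Gamma(\re F)\ne0$. Replacing $F$ by $-F$ if necessary, we have $c_0>0$. For $t>0$ set $H_1:=t(F-\Gamma(F))$ and $H_2:=t(\re F-\Gamma(\re F))$. Then
\[
|1+H_1-H_2|^2=(1-tc_0)^2+t^2\big(\im F-\im\Gamma(F)\big)^2\le1-2tc_0+Ct^2 ,
\]
and it suffices to take $t$ small.
\end{proof}

Next we show that $\Gamma$ describes every bounded solution whose boundary values are nearly periodic, in any dimension and with an algebraic rate. Here $\C$ is identified with any coordinate plane of $\R^N$.

\begin{theorem}\label{thm:layer}
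There is $\kappa=\kappa(n,N,p)\in(0,1)$ with the following property. Let $P\in\Pc_0$ with $\|P\|_\beta\le1$, and let $R\ge4$. Let $u\in C(\overline{Q_R};\R^N)$ be $p$-harmonic in $Q_R\subset\R^n$, with
\[
|u|\le1\ \text{ in }Q_R,\qquad|u(x',0)-P(x_1)|\le R^{-2p}\ \text{ for }|x'|<R .
\]
Then $|u(te_n)|\le cR^{-\kappa}$ for $\frac14\sqrt R\le t\le\sqrt R$.
\end{theorem}

\begin{proof}
Put $V(x):=V_P(x_1,x_n)$, which is $p$-harmonic in $\{x_n>0\}$ and satisfies $|V|\le1$. Let
\[
w:=u-V,\qquad\sigma:=A(\nabla u)-A(\nabla V),\qquad D:=\sigma\cdot\nabla w,\qquad\rho:=R^{-2p}.
\]
We apply Lemma~\ref{lem:local} to $u$ and to $V$ around the points $(x',0)$, with $b=P(x_1)$, $\eta=\rho$ and $\Lambda=2$. This gives
\begin{equation}\label{eq:thin}
|w|+\rho\,(|\nabla u|+|\nabla V|)\le c\rho^\beta\qquad\text{for }|x'|\le R/4,\ \rho\le x_n\le2\rho .
\end{equation}
Set $m(r):=(\fint_{Q_r}|u|^p\dx)^{1/p}$ and $a_0:=\min\{1,p-1\}/(6p)$. We shall find $\vartheta\in(0,1)$ and $r_0\ge64$, depending only on $n,N,p$, such that
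\begin{equation}\label{eq:camp}
m(\vartheta r)\le\tfrac12\max\{m(r),r^{-a_0}\}\qquad\text{for }r_0\le r\le R/4 .
\end{equation}

Fix $r\in[64,R/4]$, and put $\lambda:=\max\{m(r),r^{-a_0}\}$ and $T:=r^{2/3}$. Then $\lambda^p\ge r^{-1/6}$ and $T\le r/4$. From \eqref{eq:decay} we obtain
\begin{equation}\label{eq:V}
\int_{Q_r}\big(|V|^p+|w|^p\big)\dx\le c\lambda^pr^n,\qquad|V|\le cr^{-2/3}\ \text{ and }\ |\nabla V|\le c\lambda/r\ \text{ for }x_n\ge T .
\end{equation}

{\it Step 1: an energy bound.} Let $\zeta_1$ be a cut-off that equals $1$ on $Q_{r/2}$, vanishes near the side and the top of $Q_r$, and has $|\nabla\zeta_1|\le c/r$. Let $\zeta_2:=\min\{1,(x_n/\rho-1)_+\}$, $\zeta:=\zeta_1\zeta_2$ and $q:=\max\{2,p\}$. We claim that
\begin{equation}\label{eq:cacc}
I:=\int D\zeta^q\dx\le c\lambda^pr^{n-p}.
\end{equation}
By \eqref{eq:thin}, every term below that contains $\nabla\zeta_2$ is at most
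\[
cr^{n-1}\rho^{1/2}\le cr^{n-1-p}\le c\lambda^pr^{n-p}.
\]
Testing the difference of the systems for $u$ and $V$ with $w\zeta^q$ therefore gives
\begin{equation}\label{eq:test}
I\le c\int|\sigma||w|\zeta^{q-1}|\nabla\zeta_1|\dx+c\lambda^pr^{n-p}.
\end{equation}
Write $p'=p/(p-1)$. If $p\le2$, then $|\sigma|\zeta\le c(D\zeta^2)^{1/p'}$ by \eqref{eq:alg}. So \eqref{eq:cacc} follows from Young's inequality and \eqref{eq:V}.

Let $p>2$. Now $D\simeq|\nabla V|^{p-2}|\nabla w|^2+|\nabla w|^p$ and $|\sigma|\le c|\nabla V|^{(p-2)/2}D^{1/2}+cD^{1/p'}$. Hence \eqref{eq:test}, Young's inequality and \eqref{eq:V} yield
\begin{equation}\label{eq:IK}
I\le cI_1+c\lambda^pr^{n-p},\qquad I_1:=\int|\nabla V|^{p-2}|w|^2\zeta^{p-2}|\nabla\zeta_1|^2\dx .
\end{equation}
Since $\nabla V$ may vanish, we control $I_1$ by a weighted Hardy inequality that comes from the system for $V$. Testing this system with $V|w|^2\zeta^p$, we find
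\[
J:=\int|\nabla V|^p|w|^2\zeta^p\dx\le\int|\nabla V|^{p-1}|V|\big(2|w||\nabla w|\zeta^p+p|w|^2\zeta^{p-1}|\nabla\zeta|\big)\dx .
\]
Young's inequality, the bounds $|V|\le1$ and $|w|\le2$, and \eqref{eq:V} give
\[
J\le c\int|\nabla V|^{p-2}|\nabla w|^2\zeta^p\dx+cr^{-p}\int_{Q_r}|V|^p\dx+c\lambda^pr^{n-p}\le cI+c\lambda^pr^{n-p}.
\]
By \eqref{eq:V}, the part of $I_1$ over $\{x_n\ge T\}$ is at most $c\lambda^{p-2}r^{-p}\int_{Q_r}|w|^2\dx\le c\lambda^pr^{n-p}$. By Young's inequality, for every $\eps>0$ the part over $\{x_n<T\}$ is at most
\[
\eps J+c(\eps)r^{n-1-p}T\le\eps J+c(\eps)\lambda^pr^{n-p}.
\]
Inserting these bounds into \eqref{eq:IK} and choosing $\eps$ small proves \eqref{eq:cacc}.

{\it Step 2: the trace at height $T$ is small.} Let $E:=\{|x'|<r/4,\ 2\rho<x_n<T\}$. If $p\ge2$, then $|\nabla w|^p\le cD$, and \eqref{eq:cacc} gives
\[
r^{1-n}\int_E|\nabla w|\dx\le c\lambda\,(T/r)^{1/p'}=c\lambda\,r^{-1/(3p')}.
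\]
If $p<2$, then $|\nabla u|+|\nabla V|\le c/x_n$ in $E$ by \eqref{eq:int}. So $|\nabla w|\le cD^{1/2}x_n^{(p-2)/2}$, and
\[
r^{1-n}\int_E|\nabla w|\dx\le c\lambda^{p/2}(T/r)^{(p-1)/2}\le c\lambda\,r^{a_0/2-(p-1)/6}\le c\lambda\,r^{-(p-1)/12}.
\]
Moreover, $|w(x',2\rho)|\le c\rho^\beta\le c/r$ by \eqref{eq:thin}, and $|V(x',T)|\le cr^{-2/3}$. Integrating in $x_n$, we conclude that, for some $\gamma_1=\gamma_1(p)>0$,
\begin{equation}\label{eq:trace}
\fint_{\{|x'|<r/4\}}|u(x',T)|\dx'\le c\lambda\,r^{-\gamma_1}.
\end{equation}

{\it Step 3: decay.} The map $z(x):=\lambda^{-1}u(\frac r4x+Te_n)$ is $p$-harmonic in $Q_1$. Since $|\nabla u|^p\le c(D+|\nabla V|^p)$, the bounds \eqref{eq:V} and \eqref{eq:cacc} give $\|z\|_{W^{1,p}(Q_1)}\le K=K(n,N,p)$. Let $\tau$ and $\eps_0$ be given by Lemma~\ref{lem:comp} for this $K$ and $\alpha=\frac12$. By \eqref{eq:trace}, $\|z\|_{L^1(S_1)}\le\eps_0$ if $r\ge r_0$ and $r_0$ is large. Hence $\fint_{Q_\tau}|z|^p\dx\le4^{-p}$.

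Put $\vartheta:=\tau/4$. The cylinder $Q_{\vartheta r}$ is covered by $Q_{\vartheta r}+Te_n$ and the slab $\{x_n\le T\}$, on which we use $|u|\le1$. After enlarging $r_0$ we get
\[
m(\vartheta r)^p\le\Big(\frac\lambda4\Big)^p+\frac T{\vartheta r}\le\Big(\frac\lambda4\Big)^p+\vartheta^{-1}r^{-1/6}\lambda^p\le\Big(\frac\lambda2\Big)^p .
\]
This is \eqref{eq:camp}.

To finish, we may assume $R\ge r_0^2$, since $|u|\le1$. Let $r_j:=\vartheta^jR/4$, and let $j$ be the last index with $r_j\ge2\sqrt R$. Iterating \eqref{eq:camp}, we obtain $m(r_j)\le\max\{2^{-j},R^{-a_0/2}\}\le cR^{-\kappa}$ for some $\kappa\in(0,1)$. Now apply \eqref{eq:int} in $B_{t/2}(te_n)\subset Q_{r_j}$.
\end{proof}

We can now strengthen Lemma~\ref{lem:first}. The factor $\theta$ may be replaced by an arbitrarily small $\eps$, while the amplitude of the profiles grows only like a small power of $1/\eps$.

\begin{theorem}\label{thm:gain}
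Let $p\ne2$ and $s\in(0,\frac12]$. There is $C_s=C_s(p)\ge1$ such that for every $\eps\in(0,\frac12]$ there exist $P_1,P_2\in\Pc_0$ with
\[
|1+P_1-P_2|\le\eps,\qquad\|P_i\|_\infty\le C_s\eps^{-s},\qquad\|P_i\|_\beta\le\eps^{-C_s}\qquad(i=1,2).
\]
\end{theorem}

\begin{proof}
Fix $H_1,H_2,\theta$ from Lemma~\ref{lem:first}. In this proof the constants $c$ and $c_1$ depend only on $p$ and on this choice. Put $\mu:=s/2$, and choose $\theta_1\in(0,\theta]$ with
\begin{equation}\label{eq:theta}
\theta^\mu+2\theta_1^\mu\le1 .
\end{equation}
We construct an integer $M=M(p,s)\ge2$, functions $F_j,G_j\in\Pc$ and numbers $\delta_j$, with $\delta_0=1$ and $\delta_{j+1}/\delta_j\in\{\theta,\theta_1\}$, such that
\begin{equation}\label{eq:ind}
\|F_j-G_j\|_\infty\le\delta_j,\qquad[F_j]_\beta,\,[G_j]_\beta\le\delta_jM^{j\beta},\qquad|\Gamma(F_j)-\Gamma(G_j)|\ge\delta_j^\mu .
\end{equation}
We start with $F_0=1$ and $G_0=0$.

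Suppose that \eqref{eq:ind} holds for some $j$. Drop the index $j$ and write $k:=M^j$. For a large number $R$ and an integer $l\ge R$, both to be chosen independently of $j$ and $M$, define
\begin{align*}
F'&:=F+(F-G)H_1(lk\,\cdot),&\tilde F&:=V_{F'}\big(\cdot,\sqrt R/(lk)\big),\\
G'&:=G+(F-G)H_2(lk\,\cdot),&\tilde G&:=V_{G'}\big(\cdot,\sqrt R/(lk)\big).
\end{align*}
These functions belong to $\Pc$. By Lemma~\ref{lem:first} and Lemma~\ref{lem:global},
\begin{equation}\label{eq:new}
\begin{gathered}
\|F'-G'\|_\infty\le\theta\delta,\qquad\|F'-F\|_\infty+\|G'-G\|_\infty\le c\delta,\\
[F']_\beta+[G']_\beta+[\tilde F]_\beta+[\tilde G]_\beta\le c\delta(lk)^\beta .
\end{gathered}
\end{equation}
We claim that $R$ and $l$ can be chosen so that
\begin{equation}\label{eq:tilde}
\|\tilde F-F\|_\infty\le\theta_1\delta,\qquad\|\tilde G-G\|_\infty\le\theta_1\delta .
\end{equation}
Fix $y_0\in\R$. Lemma~\ref{lem:global}, with comparison datum $F$ and $\eta=c\delta$, gives $|V_{F'}(y,t)-F(y)|\le c\delta(1+(kt)^\beta)$. Since $l\ge R$, there is $c_1\ge\|H_1\|_\beta$ such that
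\[
u(y,t):=\frac1{c_1\delta}\Big(V_{F'}\big(y_0+\tfrac y{lk},\tfrac t{lk}\big)-F(y_0)\Big)
\]
satisfies $|u|\le1$ in $Q_R\subset\R^2$. The profile
\[
P(y):=\frac{(F-G)(y_0)}{c_1\delta}\,H_1(lky_0+y)
\]
lies in $\Pc_0$ and has $\|P\|_\beta\le1$. By \eqref{eq:ind}, $|u(y,0)-P(y)|\le c(R/l)^\beta$ for $|y|<R$. If $c(R/l)^\beta\le R^{-2p}$, Theorem~\ref{thm:layer} gives $|\tilde F(y_0)-F(y_0)|\le cR^{-\kappa}\delta$. The same argument applies to $G$. Choosing first $R$ and then $l$ large proves \eqref{eq:tilde}.

By \eqref{eq:inv}, $\Gamma(\tilde F)=\Gamma(F')$ and $\Gamma(\tilde G)=\Gamma(G')$. Consequently,
\[
\delta^\mu\le|\Gamma(F)-\Gamma(\tilde F)|+|\Gamma(F')-\Gamma(G')|+|\Gamma(\tilde G)-\Gamma(G)| .
\]
In view of \eqref{eq:theta}, at least one of the following holds:
\[
|\Gamma(F')-\Gamma(G')|\ge(\theta\delta)^\mu,\qquad|\Gamma(F)-\Gamma(\tilde F)|\ge(\theta_1\delta)^\mu,\qquad|\Gamma(G)-\Gamma(\tilde G)|\ge(\theta_1\delta)^\mu .
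\]
In other words, either the new pair keeps most of the gap, or one of the two errors is itself strongly amplified by $\Gamma$. We take the corresponding pair $(F',G')$, $(F,\tilde F)$ or $(G,\tilde G)$ as $(F_{j+1},G_{j+1})$. We put $\delta_{j+1}:=\theta\delta$ in the first case and $\delta_{j+1}:=\theta_1\delta$ in the other two. If $M$ is so large that $cl^\beta\le\theta_1M^\beta$, with $c\ge1$ as in \eqref{eq:new}, then \eqref{eq:new} and \eqref{eq:tilde} give \eqref{eq:ind} for $j+1$.

Each new function is within $c\delta_j$ of $F_j$ or of $G_j$, and $\delta_j\le\theta^j$. Hence $\|F_j\|_\infty+\|G_j\|_\infty\le c$ for all $j$.

Given $\eps$, let $j$ be the first index with $\delta_j^{1-\mu}\le\eps$. Then $\delta_j\ge\theta_1\eps^2$. With $b:=\Gamma(F_j)-\Gamma(G_j)$, define
\[
P_1:=\frac{F_j-\Gamma(F_j)}b,\qquad P_2:=\frac{G_j-\Gamma(G_j)}b .
\]
Then $P_1,P_2\in\Pc_0$ and $|1+P_1-P_2|=|F_j-G_j|/|b|\le\delta_j^{1-\mu}\le\eps$. Moreover,
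\[
\|P_i\|_\infty\le c\delta_j^{-\mu}\le c\theta_1^{-\mu}\eps^{-s},\qquad[P_i]_\beta\le M^j\le\delta_j^{-\log M/\log(1/\theta)} .
\]
Since $\delta_j\ge\theta_1\eps^2$ and $\eps\le\frac12$, the assertion follows for $C_s$ large.
\end{proof}

\section{The proof of Theorem~\ref{thm:main} for general domains}\label{S4}

All boundary data constructed at finite stages of this section are Lipschitz, and we measure their size in $C^{0,\beta}$. We first show that a modulated profile from $\Pc_0$ can be added to a datum with little effect on the solution. It is essential that the exponent $B$ below depends only on $n$, $N$ and $p$.

\begin{lemma}\label{lem:one}
There exist $B=B(n,N,p)\ge1$ and $\Lambda_*=\Lambda_*(n,N,p,\Omega)\ge2$ with the following property. Let $\Lambda\ge\Lambda_*$ and $i\in\{1,\dots,n\}$, and identify $\C$ with a coordinate plane of $\R^N$. Let $g:\partial\Omega\to\R^N$ and $b:\partial\Omega\to\C$ be Lipschitz, and let $P\in\Pc_0$. Assume that
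\[
\|g\|_\beta,\ \|b\|_\beta,\ \|P\|_\beta\le\Lambda,\qquad b=0\ \text{ on }\{|\nu_i|\ge0.9\}.
\]
Then $g'(x):=g(x)+b(x)P(\Lambda^Bx_i)$ satisfies
\[
\|g'\|_\beta\le\Lambda^{B+3},\qquad\|u_{g'}-u_g\|_{L^1(\Omega)}\le\Lambda^{-1}.
\]
\end{lemma}

\begin{proof}
Put $k:=\Lambda^B$ and $R:=k^{1/(8p)}$. We have $\|g'\|_\beta\le2\Lambda^2k^\beta\le\Lambda^{B+3}$. By the convex hull property and Lemma~\ref{lem:global},
\begin{equation}\label{eq:ug}
|u_{g'}|\le2\Lambda^2,\qquad[u_{g'}]_\beta\le c\Lambda^2k^\beta .
\end{equation}
Fix $x^0\in\partial\Omega$, and take orthonormal coordinates $y$ centred at $x^0$ with $e_n=\nu(x^0)$. Near $x^0$ the boundary is a graph $y_n=\phi(y')$ with $|\phi(y')|\le c_\Omega|y'|^2$. If $|\nu_i(x^0)|<0.9$, we choose the $y_1$-axis so that
\[
x_i=x^0_i+\omega y_1+\nu_i(x^0)y_n,\qquad\omega:=\sqrt{1-\nu_i(x^0)^2}\in[0.4,1].
\]
Otherwise $b(x^0)=0$, and we put $\omega:=1$.

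Let $r:=R/(k\omega)$ and $t_0:=2c_\Omega r^2$. For large $\Lambda$, the closure of the cylinder $Q_r+t_0e_n$ lies in $\Omega$. Compare $u_{g'}(y',t_0)$ with $g'(y',\phi(y'))$ by means of \eqref{eq:ug}, and then freeze $g$ and $b$ at $x^0$. In both cases this gives, for $|y'|<r$,
\[
\big|u_{g'}(y',t_0)-g(x^0)-b(x^0)P(kx_i^0+k\omega y_1)\big|\le c\Lambda^2\big((kr^2)^\beta+r^\beta\big)\le c\Lambda^2(R^2/k)^\beta .
\]
Since $\beta>\frac12$, we have $c(R^2/k)^\beta\le cR^{1-4p}\le R^{-2p}$ for large $\Lambda$. So Theorem~\ref{thm:layer} applies to the map
\[
u(y):=\frac{u_{g'}\big(y/(k\omega)+t_0e_n\big)-g(x^0)}{4\Lambda^2}
\]
and the profile $b(x^0)P(kx_i^0+\cdot)/(4\Lambda^2)$.

Put $\rho_1:=\sqrt R/k$. For large $\Lambda$, the number $k\omega(\rho_1-t_0)=\omega\sqrt R-O(R^2/k)$ lies in $[\frac14\sqrt R,\sqrt R]$. Therefore
\[
\big|u_{g'}\big(x^0+\rho_1\nu(x^0)\big)-g(x^0)\big|\le c\Lambda^2R^{-\kappa}\qquad\text{for every }x^0\in\partial\Omega .
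\]
Now apply Lemma~\ref{lem:stab} with $\rho:=R^{-\kappa}$ and with $c\Lambda^2$ in place of $\Lambda$. It yields
\[
\|u_{g'}-u_g\|_{L^1(\Omega)}\le c\Lambda^2R^{-\kappa/(2p+2)}.
\]
With $B:=32p(2p+2)/\kappa$ the right hand side equals $c\Lambda^{-2}$, which is at most $\Lambda^{-1}$ for large $\Lambda$.
\end{proof}

From now on $p\neq2$ and $N\ge2$. We fix, in this order,
\[
m:=n(N-1),\qquad B_1:=(2B+6)^m,\qquad s:=\frac1{2B_1},\qquad a:=\frac1{C_s},
\]
where $C_s$ comes from Theorem~\ref{thm:gain}. These numbers depend only on $n$, $N$ and $p$.

\begin{lemma}\label{lem:cycle}
There is $\Lambda_{**}=\Lambda_{**}(n,N,p,\Omega)$ with the following property. Let $\Lambda\ge\Lambda_{**}$, and let $g,h:\partial\Omega\to\R^N$ be Lipschitz with $\|g\|_\beta,\|h\|_\beta\le\Lambda$. Put $\delta:=\|g-h\|_\infty$. Then there are Lipschitz maps $g',h'$ with $\|g'\|_\beta,\|h'\|_\beta\le\Lambda^{B_1}$ such that
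\begin{gather}
\|g'-h'\|_\infty\le\sqrt N\,\Lambda^{-a}\delta,\qquad\|g'-g\|_\infty+\|h'-h\|_\infty\le c\Lambda^{as}\delta,\label{eq:c1}\\
\|u_{g'}-u_g\|_{L^1(\Omega)}+\|u_{h'}-u_h\|_{L^1(\Omega)}\le\Lambda^{-1}.\label{eq:c2}
\end{gather}
\end{lemma}

\begin{proof}
Let $P_1,P_2$ be given by Theorem~\ref{thm:gain} for $\eps:=\Lambda^{-a}$. Then $\|P_1\|_\beta,\|P_2\|_\beta\le\Lambda$, and $|P_1|,|P_2|\le c\Lambda^{as}$. Choose Lipschitz functions $\chi_1,\dots,\chi_n:\partial\Omega\to[0,1]$ with $\chi_i=1$ on $\{|\nu_i|\le0.8\}$ and $\chi_i=0$ on $\{|\nu_i|\ge0.9\}$. Since $n\ge2$, at every boundary point some $\chi_i$ equals $1$. For $1\le l\le N-1$, let $\pi_l$ be the projection onto the plane of the coordinates $l$ and $l+1$ of $\R^N$.

We perform $m$ steps, indexed by the pairs $(l,i)$ in lexicographic order. Let $g,h$ denote the current data and $L\ge\Lambda$ the current bound for their $C^{0,\beta}$ norms. In step $(l,i)$ we identify the range of $\pi_l$ with $\C$ and put $b:=\chi_i\,\pi_l(g-h)$, so that $\|b\|_\beta\le cL\le L^2$. We replace $g$ and $h$ by
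\[
g+b\,P_1(L^{2B}x_i)\qquad\text{and}\qquad h+b\,P_2(L^{2B}x_i).
\]
By Lemma~\ref{lem:one}, applied with $L^2$ in place of $\Lambda$, the new norms are at most $L^{2B+6}$, and each of the two solutions changes by at most $L^{-2}$ in $L^1(\Omega)$. After $m$ steps we obtain the bound $\Lambda^{B_1}$, and also \eqref{eq:c2} if $\Lambda\ge2m$.

Step $(l,i)$ leaves the components of $g-h$ outside the $l$-th plane unchanged. It multiplies $\pi_l(g-h)$ by the complex number
\[
(1-\chi_i)+\chi_i\,(1+P_1-P_2)(L^{2B}x_i).
\]
This number has modulus at most $1$ everywhere, and at most $\eps$ where $\chi_i=1$. In particular, $|g-h|$ never increases, which gives the second estimate in \eqref{eq:c1}. After the steps $(l,1),\dots,(l,n)$ we have $|\pi_l(g-h)|\le\eps\delta$ on all of $\partial\Omega$, and later steps do not change the $l$-th component. So at the end every component of $g-h$ is bounded by $\eps\delta$. This is the first estimate in \eqref{eq:c1}.
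\end{proof}

\begin{proof}[The proof of Theorem~\ref{thm:main}]
Let $g_0,h_0$ be Lipschitz; from here on the subscript counts the stages of an iteration. Take $\Lambda_0\ge\max\{2,\Lambda_{**},\|g_0\|_\beta,\|h_0\|_\beta\}$ with $\sqrt N\Lambda_0^{-a}\le1$, and set $\Lambda_{j+1}:=\Lambda_j^{B_1}$. Applying Lemma~\ref{lem:cycle} repeatedly, we obtain Lipschitz data $g_j,h_j$ with $\|g_j\|_\beta,\|h_j\|_\beta\le\Lambda_j$.

The numbers $\delta_j:=\|g_j-h_j\|_\infty$ do not increase. Since $1/B_1=2s$, the first estimate in \eqref{eq:c1} gives
\[
\delta_j\le\sqrt N\Lambda_{j-1}^{-a}\delta_0=\sqrt N\Lambda_j^{-2as}\delta_0\qquad\text{for }j\ge1 .
\]
Put $\gamma:=2as^2\in(0,1)$. The second estimate in \eqref{eq:c1} now yields, for $j\ge1$,
\begin{equation}\label{eq:sup}
\|g_{j+1}-g_j\|_\infty+\|h_{j+1}-h_j\|_\infty\le c\delta_0\Lambda_j^{-as}=c\delta_0\Lambda_{j+1}^{-\gamma}.
\end{equation}
We define
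\[
\alpha:=\beta\gamma/4,
\]
which depends only on $n$, $N$ and $p$. The interpolation inequality $\|\varphi\|_\alpha\le3\|\varphi\|_\infty^{1-\alpha/\beta}\|\varphi\|_\beta^{\alpha/\beta}$ and \eqref{eq:sup} give, for $j\ge1$,
\begin{equation}\label{eq:hol}
\|g_{j+1}-g_j\|_\alpha+\|h_{j+1}-h_j\|_\alpha\le c\,(1+\delta_0)\Lambda_{j+1}^{-\gamma/2}.
\end{equation}
The right hand side is summable and $\delta_j\to0$. Hence $g_j$ and $h_j$ converge in $C^{0,\alpha}$ to one and the same map $f$.

By \eqref{eq:c2}, the sequences $u_{g_j}$ and $u_{h_j}$ converge in $L^1(\Omega)$. By \eqref{eq:closed}, their limits $u$ and $v$ are solutions with datum $f$. Moreover,
\begin{equation}\label{eq:final}
\|u-u_{g_0}\|_{L^1(\Omega)}+\|v-u_{h_0}\|_{L^1(\Omega)}\le\sum_{j\ge0}\Lambda_j^{-1}\le2\Lambda_0^{-1}.
\end{equation}
Taking $g_0=g$, $h_0=h$ and $\Lambda_0$ large proves (ii).

For (i), take $\Lambda_0$ large, $g_0:=g$ and $h_0:=g+\Lambda_0^{-1/2}e_1$. Then $u_{h_0}=u_g+\Lambda_0^{-1/2}e_1$, and \eqref{eq:final} gives
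\[
\ell:=\|u-v\|_{L^1(\Omega)}\ge|\Omega|\Lambda_0^{-1/2}-2\Lambda_0^{-1}>0 .
\]
Since $as\le\frac14$, we also have $\|g_1-g_0\|_\infty\le c\Lambda_0^{as-1/2}\le c\Lambda_1^{-\gamma}$. Interpolating as in \eqref{eq:hol} and summing, we get $\|f-g\|_\alpha\le c\sum_{j\ge1}\Lambda_j^{-\gamma/2}$. This is at most $\eps$ for large $\Lambda_0$.

Finally, let $\ell'\in(0,\ell)$. By Lemma~\ref{lem:stab} and the intermediate value theorem, for each large $j$ there is $t_j\in[0,1]$ such that $f_j:=(1-t_j)g_j+t_jh_j$ satisfies $\|u_{f_j}-u\|_{L^1(\Omega)}=\ell'$. The data $f_j$ converge to $f$ in $C^{0,\alpha}$. So \eqref{eq:closed} provides a solution with datum $f$ whose $L^1$ distance from $u$ equals $\ell'$. Different values of $\ell'$ give different solutions, and (i) follows.
\end{proof}

\begin{proof}[The proof of Corollary~\ref{cor:par}]
Let $u\ne v$ and $h_j$ be as in the proof of (i), and put $u_0:=u$ and $v_j:=u_{h_j}$. The stationary map $u$ is one weak solution of \eqref{eq:par}. We construct another.

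By the theory of monotone operators there is
\[
w_j\in C([0,\infty);L^2(\Omega))\cap L^p_{\rm loc}([0,\infty);W^{1,p}_0(\Omega))
\]
with $w_j(0)=u-v$ such that $z_j:=v_j+w_j$ solves $\partial_tz_j=\Div A(\nabla z_j)$. Testing with $(e\cdot z_j-M)_+e$ shows that the maps $z_j$ are uniformly bounded. Since $v_j$ is $p$-harmonic, testing with $w_j$ gives
\begin{equation}\label{eq:energy}
\int_0^\infty\!\!\int_\Omega D_j\dx\dt\le\tfrac12\|u-v\|_{L^2(\Omega)}^2,\qquad D_j:=D(\nabla z_j,\nabla v_j).
\end{equation}
Lemma~\ref{lem:global} gives $|\nabla v_j|\le Cd^{\alpha-1}$ uniformly in $j$. Hence $\nabla z_j$ is bounded in $L^p((0,T)\times K)$ for all $T>0$ and all compact $K\subset\Omega$.

For $p>\frac{2n}{n+2}$, bounded solutions of the parabolic $p$-Laplace system and their spatial gradients are locally H\"older continuous, with bounds in terms of local $L^p$ norms of the gradient \cite[Chapters VIII and IX]{DiB93}. So, along a subsequence, $z_j\to z$ and $\nabla z_j\to\nabla z$ locally uniformly in $(0,\infty)\times\Omega$. Since $z_j(0)\to u$ uniformly, $z$ satisfies the integral identity in the definition of a weak solution.

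To check the lateral condition, put $r:=p$ if $p>2$, and $r:=2/(3-p)\in(1,p)$ if $p<2$. In the first case $|\nabla w_j|^r\le cD_j$. In the second case \eqref{eq:alg} gives
\[
|\nabla w_j|\le cD_j^{1/p}+cD_j^{1/2}|\nabla v_j|^{(2-p)/2},\qquad\text{so}\qquad|\nabla w_j|^r\le c\,(1+D_j+|\nabla v_j|).
\]
Thus $w_j$ is bounded in $L^r(0,T;W_0^{1,r}(\Omega))$, and $z-v$ belongs to this space. Since $u-v\in W_0^{1,1}(\Omega)$, the map $z$ is a weak solution of \eqref{eq:par}.

By \eqref{eq:energy} and Fatou's lemma, $\int_0^\infty\int_\Omega D(\nabla z,\nabla v)\dx\dt<\infty$. For the stationary solution this integral is infinite, because $\nabla u\not\equiv\nabla v$. Hence $z\ne u$.
\end{proof}

\end{document}
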